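# A bordered Kauffman-state construction of the full knot Floer complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ozsváth and Szabó slice a knot diagram to construct a complex over $\mathbb F[U,V]/(UV)$ generated by Kauffman states. We remove the relation $UV=0$. Using strand diagrams on a cylinder, we build, one slice at a time, a complex over $\mathbb F[U,V]$ generated by Kauffman states. We prove that it is homotopy equivalent to the full knot Floer complex.

## 1. Introduction

Let $\mathbb F=\mathbb Z/2$, and let $CFK(K)$ be the full knot Floer complex of a knot $K$, over $\mathbb F[U,V]$.

**Previous results.** The main theorem of [OS1] constructs a knot invariant $\mathcal J(K)$ by cutting a diagram into elementary pieces. It is the homology of a complex over $\mathbb F[U,V]/(UV)$ generated by Kauffman states. By [OS2, Theorem 1.1], $\mathcal J(K)\cong H(CFK(K)/UV)$.

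The quotient discards terms of the differential that are used to define $\Upsilon$, the invariants $V_k$, and $HF^-$ of surgeries. The full complex has a Kauffman-state model whose differential counts holomorphic discs [OS3]. It also has a global combinatorial model, the grid complex, with factorially many generators [MOS, MOST]. Ozsváth and Szabó introduced the pong algebra as a step towards removing the relation $UV=0$, and studied its $A_\infty$ structure and deformations [OS4, OS5]. To my knowledge, no slice-by-slice construction of the full complex has been given.

**The result.** Let $D$ be an oriented diagram of $K$, cut by horizontal lines into $N$ pieces. Each piece contains one maximum, one minimum or one crossing. Mark the edge containing the top maximum.

**Theorem.** There are explicit differential graded (dg) categories $\mathcal A_n$, with $\mathcal A_0=\mathbb F[U,V]$, whose morphism spaces are finite-dimensional in each degree. To each cutting line meeting $D$ in $2n$ points we associate a finite curved type D structure over $\mathcal A_n$, with the following properties.

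1. Its generators are the partial Kauffman states above the line. It is obtained from the preceding structure by a finite algebraic operation. This operation depends only on the intervening piece and on the orientations and matching of its incoming strands.
2. Below the last piece one obtains a bigraded complex $\mathcal K(D)$, freely generated over $\mathbb F[U,V]$ by the Kauffman states of $D$, and
$$\mathcal K(D)\simeq CFK(K).$$
In particular its homotopy type is a knot invariant, and $H(\mathcal K(D)/UV)\cong\mathcal J(K)$.
3. If each line meets $D$ in at most $w$ points and has at most $s$ partial states, then $\mathcal K(D)$ can be computed in time $(sN^w)^{O(1)}$.

Since $s\le 3^N$, the time is $2^{O(N)}$ whenever $w=O(N/\log N)$. The grid complex of the same diagram has $N!$ generators.

We work with relative bigradings; the absolute ones are fixed by the usual normalization. I do not treat integer coefficients or isotopy invariance of the intermediate structures.

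The only Floer-theoretic input to the proof that $\mathcal K(D)\simeq CFK(K)$ is the following.

**Grid theorem** ([MOS, §3]; see also [MOST]). Take a toroidal grid diagram of $K$. Give its $O$-markings distinct variables, one of which is $U$, and give every $X$-marking the variable $V$. The complex that counts empty rectangles, weighted by the markings they contain, is bigraded homotopy equivalent to $CFK(K)$ over $\mathbb F[U,V]$.

This is their filtered statement, with $V$ recording the Alexander filtration.

**Sources of ideas.** Our categories are quotients of a periodic version of the algebras of [PV]. Cylindrical nilCoxeter categories appear in [MR], and the pong algebra is a folded relative. Slicing grid diagrams goes back to [LOT], and curvature is used as in [OS2, Z]. The cap operation is a form of Knörrer periodicity [Kn]. The hooks in §4 are suggested by the exact triangles of [A]. The new ingredients are the relations $\Omega_\pm=1$, two commuting functors that erase a strand, and an adjunction (Proposition 3).

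## 2. The categories

### Strand diagrams

Let $R$ be a polynomial ring over $\mathbb F$ in finitely many variables, including $U$ and $V$. Let $\mathfrak m$ be the ideal generated by the variables. We adjoin further variables as needed.

A *slice* is a set $Y\subset S^1=\mathbb R/\mathbb Z$ of $2n$ points, called *marks*. Each mark also names a variable. A *configuration* is a finite subset of $S^1\setminus Y$. We use the same letters for points and for their lifts to $\mathbb R$.

A *diagram* $f:\mathbf x\to\mathbf y$ is a bijection between the lifts of two configurations that commutes with translation by $1$. The strand from $x$ *overtakes* the strand from $x'$ if $x<x'$ and $f(x)>f(x')$. Let $\operatorname{cr}(f)$ count these crossings up to translation. For a real number $p$, let $n_p^+(f)$ and $n_p^-(f)$ count the strands that cross $p$ rightwards and leftwards.

The objects of $\mathcal P_k(Y)$ are the $k$-point configurations. The morphisms are $R$-linear combinations of diagrams. A product is zero if two strands cross twice. Otherwise
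$$g\cdot f=\prod_{p\in Y}p^{\,n_p^+(f)+n_p^+(g)-n_p^+(g\circ f)}\;(g\circ f).$$
The differential is
$$df=\sum_{f'}\prod_{p\in Y}p^{\,n_p^+(f)-n_p^+(f')}\;f',$$
summed over the resolutions $f'$ of one crossing that satisfy $\operatorname{cr}(f')=\operatorname{cr}(f)-1$.

With all variables set to $1$, this is the nilCoxeter dg category of the extended affine symmetric group. That category is generated by crossingless diagrams and adjacent transpositions $\sigma$, with $d\sigma=1$. The general case is obtained by rescaling $f$ by $\prod p^{(n_p^++n_p^-)/2}$, so it is also a dg category.

We name three kinds of diagram, each of which fixes all other points:

- the *chord* $[x\to x']$ moves one point from $x$ to $x'$;
- the *transposition* $\tau(x,x')$ exchanges two points with $x<x'<x+1$;
- $t_x^{\pm1}$ moves $x$ to $x\pm1$.

A configuration is *degenerate* if two of its points lie in one component of $S^1\setminus Y$. It is then contractible, because some adjacent transposition has differential $1$.

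Put $\Omega_\pm=\sum_x t_x^{\pm1}$. These elements are closed, since resolving the crossing of $t_x$ with $y$ gives the same diagram as resolving the crossing of $t_y$ with $x$. They are central, since an adjacent transposition $\sigma=\tau(x,y)$ satisfies $t_y\sigma=\sigma t_x$ and $t_x\sigma=\sigma t_y=0$, and commutes with the other $t_z$. Define
$$\mathcal A(Y)=\mathcal P_{n+1}(Y)/(\Omega_+-1,\ \Omega_--1).$$
For $R=\mathbb F[U,V,Y]$ this is the category $\mathcal A_n$ of the theorem. When $n=0$, every diagram becomes $1\in R$.

### Gradings and bases

Give each variable *degree* $1$, and put
$$\deg f=\tfrac12\sum_{p\in Y}(n_p^++n_p^-)(f)-\operatorname{cr}(f).$$
Then $d$ has degree $1$. This is minus the $\Delta$-grading convention of [OS1].

An *area function* is a real function $\phi$ on the variables with $\sum_{p\in Y}\phi(p)=0$. It gives $f$ the *area* $\frac12\sum_p\phi(p)(n_p^++n_p^-)(f)$, and $d$ preserves area. The elements $\Omega_\pm$ have degree and area zero, so these gradings descend to $\mathcal A(Y)$.

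Call a strand *long* if it moves left, overtakes no strand, and is overtaken by a strand of every other translation class.

**Lemma 1.** Let $n\ge1$.

(a) The morphisms $\mathbf x\to\mathbf y$ of $\mathcal P_k/(\Omega_--1)$ have an $R$-basis of triples $(x,y,g)$, where $x\in\mathbf x$, $y\in\mathbf y$, and $g:\mathbf x\setminus x\to\mathbf y\setminus y$ is a diagram. A triple is represented by $g$ together with any long strand from $x$ to $y$.

(b) The morphism spaces of $\mathcal A(Y)$ are free over $R$ and bounded below in degree. For $j\ge1$, each has at most $(j+n)^{O(n)}$ basis elements of degree at most $j$.

(c) Each morphism space of $\mathcal P_{n+1}/(\Omega_--1)$ has finitely many basis elements with given degree and given $n_p^+$, where $p$ is any mark.

*Proof.* The product $t_y^{-1}f$ is nonzero exactly when the strand ending at $y$ overtakes no strand. So a high power of $\Omega_-$ takes any diagram into the span of diagrams with a long strand. On that span, $\Omega_-$ simply prolongs the long strand. Hence $\Omega_--1$ is invertible on the quotient by that span, and (a) follows.

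The element $\Omega_+$ acts on a triple through $g$. By the mirror image of (a), $\mathcal A(Y)$ has a basis represented by one arbitrarily long strand in each direction and a diagram on the other $n-1$ strands.

If the $n+1$ strands of a diagram have displacements $a_i$, then
$$\deg f=\sum_{i<j}\bigl(|a_i|+|a_j|-|a_i-a_j|\bigr)+O(n^2).$$
Every summand is nonnegative. Pairing a strand with a very long strand in the same direction contributes $2|a_i|$. This proves (b). In (c), the degree bounds the leftward displacements of $g$ in the same way, and $n_p^+$ bounds the rightward ones. ∎

### Curved structures

A *structure* (a curved type D structure) of curvature $W\in R$ is a finite direct sum of configurations, with degree shifts, and a matrix $\delta$ of degree $1$ satisfying
$$d\delta+\delta^2=W.$$
The grading of a matrix entry is that of its label, plus the shift of its target, minus the shift of its source.

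On $\operatorname{Hom}(S,T)$ put $\partial\xi=d\xi+\delta_T\xi+\xi\delta_S$. Then $\partial^2=W_S+W_T$, so structures of a fixed curvature form a dg category. All our curvatures vanish mod $\mathfrak m$. A structure is *triangular* if $\delta$ is strictly triangular.

Fix an area function and give the generators real area shifts. A structure or morphism is *homogeneous* if all its terms have area $0$, and *filtered* if they all have area $\ge0$. The *leading part* of a filtered object consists of its terms of area $0$.

By Lemma 1(b), two standard tests apply to complexes of morphisms and their cones.

- Such a complex is acyclic if it is acyclic mod $\mathfrak m$, by the graded Nakayama lemma.
- It is acyclic if its leading part is acyclic, because the area filtration is finite in each degree.

Apply these tests to the endomorphisms of a mapping cone. They show that a closed morphism is a homotopy equivalence if its reduction mod $\mathfrak m$ is one, or if its leading part is one.

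## 3. Erasing a strand

Fix two marks $u,v\in Y$. We define a functor $F^+$ that removes these marks and one strand. Write $\hat x=\mathbf x\setminus x$.

On objects, $F^+\mathbf x=\bigoplus_{x\in\mathbf x}\hat x$. For $x-1<x'<x$ there is an arrow $\hat x\to\hat x'$. Its label is $[x'\to x]$, multiplied by those of $u,v$ that the chord crosses.

For a diagram $f$, the component $\hat x\to\widehat{f(x)}$ of $F^+f$ is zero if the strand from $x$ is overtaken. Otherwise it is $f$ with that strand erased, multiplied by

- $p$, for each leftward crossing of a mark $p\in Y$ by the erased strand;
- $p$, for each rightward crossing of $p\in\{u,v\}$ by another strand.

Define $F^-$ as the mirror image. Thus $F^-$ erases a strand that overtakes nothing. Its arrows $\hat x\to\hat x'$, for $x<x'<x+1$, are leftward chords $[x'\to x]$.

**Lemma 2.**

(a) $F^+$ is a dg functor from $\mathcal P_k(Y)$ to structures of curvature $uv\,\Omega_+$ over $\mathcal P_{k-1}(Y\setminus\{u,v\})$. It satisfies $F^+\Omega_+=1$ and $F^+\Omega_-=\Omega_-$. The mirror statements hold for $F^-$.

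(b) For $k=n+1$, these functors respect degree and every area function with $\phi(u)+\phi(v)=0$.

(c) For disjoint pairs of marks, $F^+F^-=F^-F^+$.

Consequently $F^\pm$ descend to $\mathcal A$. They act on structures by adding $F^\pm\delta$ to the arrows above, and this adds $uv$ to the curvature.

*Proof.* (a) For each mark $p$, grade the source by $n_p^-$ plus the exponent of $p$. Grade the target in the same way, but use $n_p^--n_p^+$ in place of $n_p^-$ when $p\in\{u,v\}$. All the formulas preserve these gradings. So coefficients are determined by diagrams, and we may set the variables equal to $1$.

Consider a path $\hat x\to\hat x'\to\hat x''$, where $x''<x'<x$.

- If $x-x''<1$, it cancels the resolution of $[x''\to x]$ at $x'$.
- If $x-x''=1$, it gives $t_{x'}$.
- If $x-x''>1$, it has a double crossing.

Hence $d\delta+\delta^2=\Omega_+$.

If a product has no double crossing, a strand is overtaken in it exactly when it is overtaken in one of the factors. A double crossing either survives erasure or makes the erased strand overtaken in one factor. So $F^+$ is multiplicative.

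Crossingless diagrams commute with $\delta$. For an adjacent transposition $\sigma=\tau(x_1,x_2)$, the map $F^+\sigma$ has the component $[x_2\to x_1]:\hat x_1\to\hat x_2$, and is $\sigma$ on each $\hat z$ with $z\ne x_1,x_2$. We must show $\delta\,F^+\sigma+F^+\sigma\,\delta+d(F^+\sigma)=1$.

The first two terms give the identity on $\hat x_1$ and $\hat x_2$. The third gives the identity on each $\hat z$. The entries $\hat x_2\to\hat z$ and $\hat z\to\hat x_1$ have double crossings. Each entry $\hat x_1\to\hat z$, $\hat z\to\hat x_2$ or $\hat z\to\hat z'$ is a sum of two equal terms. Thus $F^+$ commutes with the differential. The formulas for $\Omega_\pm$ follow from the definition.

(b) Put $e=0$ for an area function. For the degree, put $e=1$ and $\phi\equiv1$. Cut $S^1$ at a base point and give $\hat x$ the shift
$$\tfrac12\sum_{p\in Y,\ p<x}\phi(p)-\tfrac12\sum_{y\in\hat x}\ \sum_{p\in\{u,v\},\ p<y}\phi(p)-e\,\#\{y\in\mathbf x:y<x\}.\tag{1}$$
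Moving a point across the base point does not change (1), because $\sum_Y\phi=2e(k-1)$ and $\phi(u)+\phi(v)=2e$. Substitution shows that $F^+$ preserves the grading of an adjacent transposition and of a move across one mark. It also shows that the arrows have grading $e$.

(c) Both composites are sums over ordered pairs of distinct erased points: an upper point for $F^+$ and a lower point for $F^-$. In either order there are three kinds of arrow:

- the upper point moves left, as in $F^+$;
- the lower point moves right, as in $F^-$;
- the two are exchanged, if the lower point immediately precedes the upper, with coefficient the product of all marks between them.

On a diagram, both composites require that the upper strand is not overtaken and that the lower strand overtakes nothing. The upper strand contributes all marks it crosses leftwards, and the lower strand all marks it crosses rightwards. The other strands contribute the same factors in either order. ∎

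## 4. Inserting a pair of marks

Let $Y\neq\emptyset$, and let $[l,r]$ be a short interval disjoint from $Y$. Put $Y'=Y\cup\{u,v\}$, with $l<u<v<r$. In this section $F^-$ removes $u$ and $v$.

For an object $\mathbf y$ of $\mathcal A(Y)$ disjoint from $[l,r]$, define
$$C\mathbf y=\bigl(\mathbf y\cup l\ \rightleftarrows\ \mathbf y\cup r\bigr),$$
with arrows $[l\to r]$ and $[r\to l]$. This is a structure over $\mathcal A(Y')$ of curvature $uv$.

Define $\epsilon:F^-C\mathbf y\to\mathbf y$ as follows. It is the identity on $(\mathbf y\cup l)\setminus l$. On $(\mathbf y\cup r)\setminus y$, for $y\in\mathbf y$, it is the leftward chord $[r\to y]$ of length less than $1$. It is zero on the other generators.

This morphism is closed. We check each kind of generator.

- On $(\mathbf y\cup l)\setminus l$ there are no terms.
- On $(\mathbf y\cup r)\setminus r$ the terms sum to $1+\Omega_-=0$.
- On $(\mathbf y\cup l)\setminus y$ we get $[l\to y]+[r\to y][l\to r]=0$.
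- On $(\mathbf y\cup r)\setminus y$, the paths through $\hat y'$ with $y<y'<r$ cancel $d[r\to y]$. Those with $y'>r$ have a double crossing.

The third identity also shows that all components of $\epsilon$ have the same gradings. We shift $C\mathbf y$ to make these gradings zero.

**Proposition 3.** For every object $\mathbf x$ of $\mathcal A(Y')$, the map
$$\Phi:\operatorname{Hom}(\mathbf x,C\mathbf y)\to\operatorname{Hom}(F^-\mathbf x,\mathbf y),\qquad \xi\mapsto\epsilon\,F^-\xi,$$
is a quasi-isomorphism mod $\mathfrak m$.

*Proof.* **Step 1: half of the complex suffices.** The source, target and cone of $\Phi$ all satisfy $\partial^2=uv$. The coefficients of $u$ and of $v$ in $\partial$ therefore induce operators on homology mod $\mathfrak m$ whose anticommutator is $1$.

Use the area function with $\phi(u)=-1$, $\phi(v)=1$ and all other values zero. The two operators change area by $\pm1$. So homology that is concentrated in a single area must vanish.

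We may assume that $\mathbf x$ is nondegenerate. If it has no point in $(u,v)$, then mod $\mathfrak m$ each side lies in a single area and is acyclic.

Otherwise we may write $\mathbf x=m\cup\mathbf z$, with $u<m<v$ and $\mathbf z$ in the arc $J=(r,l+1)$. Work mod $\mathfrak m$ from now on. The source has areas $+\frac12$ and $-\frac12$, according to whether the strand from $m$ moves right or left. By the mirror image of (1), the target has the same two areas, and area $+\frac12$ is the part in which $m$ is not erased. It suffices to treat area $+\frac12$.

**Step 2: drop one relation.** The map $\Phi$ is already defined over $\mathcal P/(\Omega_--1)$. There it commutes with $\Omega_+$ and preserves $n_p^+$, for a fixed $p\in Y$. Since $\Omega_+$ raises this grading, $\Omega_+-1$ is injective on both sides.

It therefore suffices to work over $\mathcal P/(\Omega_--1)$, with the basis of Lemma 1(a). By Lemma 1(c), all the filtrations below are finite once the degree and $n_p^+$ are fixed.

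**Step 3: replace configurations by boxes.** For each $p\in Y$, choose nearby points $p^-<p<p^+$. The *hook* at $p$ is the two-term complex with arrow $[p^+\to p^-]$. A *box* is a product of hooks at distinct marks and single points. It is a cube of configurations. Choose points
$$r<o<y_0<(\text{all the }p^\pm)<z_0<l+1 .$$

The map $\Phi$ is natural in both $\mathbf z$ and $\mathbf y$ with respect to crossingless leftward chords in $J$. For $\mathbf y$, this follows from the formula for $\epsilon$. So we may substitute boxes for $\mathbf z$ and $\mathbf y$.

Every nondegenerate configuration in $J$ is isomorphic to the leftmost vertex of a box $H$ or $H\cup z_0$, where $H$ is a product of hooks. It is also isomorphic to the rightmost vertex of a box $H'$ or $H'\cup y_0$. By induction on the positions of the points, it suffices to take $\mathbf z$ of the first form and $\mathbf y$ of the second.

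Let $X$ be the source of $\Phi$ in area $+\frac12$. Filter the corresponding part of $F^-(m\cup\mathbf z)$ by the factor that contains the erased point. If that factor is a hook, the graded piece is the cone of an identity map.

Hence the target is acyclic if $z_0$ is absent. If $z_0$ is present, restriction to the substructure in which $z_0$ is erased is a quasi-isomorphism from the target onto
$$X'=\operatorname{Hom}(m\cup H,\mathbf y).$$
Let $\Theta:X\to X'$ be $\Phi$ followed by this restriction.

**Step 4: acyclic blocks.** Regard $l\rightleftarrows r$ as one more factor, called the *column*. Group the basis elements of $X$ and of $X'$ into *blocks*. A block specifies the two factors joined by the long strand, and the bijection between the lifts of the remaining factors.

The arrows within factors create no crossings. So with respect to these arrows alone, each block is a tensor product of one-strand complexes. Such a complex is acyclic in each of the following cases, because extending the strand along one of these arrows is an isomorphism:

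- the strand is long, and starts or ends at a hook;
- it goes from a hook to a different lifted hook on its left;
- it ends at the column and does not start at the adjacent lift of $m$.

Call a block *essential* if none of these cases occurs. In an essential block of $X$, the long strand goes from $z_0$ to $y_0$, and $m$ goes to the adjacent lift of $r$. In an essential block of $X'$, the long strand goes from $m$ to $y_0$. In both, each remaining strand goes from a hook to the same hook or to one further right.

Put $\nu=n_o^+-n_o^-$, and let $k$ be the number of strands in $X$. Filter $X$ and $X'$ respectively by
$$\lambda(f)=\operatorname{cr}(f)+(k-1)\nu(f),\qquad \mu(g)=\operatorname{cr}(g)+(k-2)\nu(g)+2n_u^+(g).$$
Here $n_u^+$ refers to the position of the removed mark.

Both functions are unchanged by prolonging a long strand, and both are constant on blocks. Multiplication by $\Omega_-$ does not increase them, and $d$ strictly lowers them. So the associated graded complexes are the direct sums of the blocks.

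If $z_0$ or $y_0$ is absent, both sides of $\Phi$ are now seen to be acyclic. Assume that both are present.

**Step 5: $\Theta$ is filtered.** Let $f$ be a diagram with $g=\Theta f\ne0$. Let $f'$ be $f$ with the strand from $z_0$ erased. That strand overtakes nothing, and no strand of $f'$ crosses $u$ or $v$ leftwards.

Number the lifted source factors consecutively, with $1,\dots,k$ lying in $(o,o+1)$. Do the same for the target factors. Then $z_0$ has number $k-1$ and the column has number $k$.

Suppose the erased strand ends at number $j+kq$, where $1\le j\le k$. Then $q=\nu(f)-\nu(f')$, and the strand is crossed $(k-1)-(j+kq)+\nu(f)$ times. Therefore
$$\lambda(f)=\operatorname{cr}(f')+k\,\nu(f')+k-1-j.$$

If $f$ ends in $\mathbf y\cup l$, then $j=k$ and $g=f'$. If $f$ ends in $\mathbf y\cup r$, then $g$ is $f'$ followed by a chord that has $k-1-j$ crossings and does not cross $o$. Put $b=\nu(g)-n_u^+(g)$. In the two cases respectively,
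$$\mu(g)-\lambda(f)=1-2b\qquad\text{and}\qquad\mu(g)-\lambda(f)=-2b .$$

Now $b=b_1-b_2$. Here $b_1\in\{0,1\}$ records whether the strand from $m$ crosses $o$. The number $b_2\in\{0,1\}$ records whether a strand of $f'$ enters $r$ from the right.

If $m$ goes to the adjacent $r$, then $b_1=b_2=0$. Otherwise $b_1=1$, and $b_2=0$ whenever $f$ ends in $\mathbf y\cup l$. Thus $\mu(g)\le\lambda(f)$, with equality on essential blocks.

On an essential block, $\Theta$ erases the long strand, extends $m\to r$ to a long strand $m\to y_0$, and leaves the hook strands alone. So it maps the essential blocks of $X$ isomorphically onto those of $X'$. All other blocks are acyclic, so $\Theta$ is a quasi-isomorphism. ∎

A *triple* $(T',T,\epsilon)$ consists of structures over $\mathcal A(Y')$ and $\mathcal A(Y)$, of curvatures $W+uv$ and $W$, and a closed morphism $\epsilon:F^-T'\to T$. Call it *good* if the following two conditions hold mod $\mathfrak m$:

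- $T'$ is homotopy equivalent to a triangular structure;
- $\Phi:\operatorname{Hom}(S,T')\to\operatorname{Hom}(F^-S,T)$ is a quasi-isomorphism for every configuration $S$.

The second condition then holds for every $S$ that is homotopy equivalent to a triangular structure.

**Lemma 4.**

(a) The triple $(C\mathbf y,\mathbf y,\epsilon)$ is good. It remains good after applying any sequence of functors $F^+$ that remove marks of $Y$ without exhausting $Y$.

(b) Let $(T_i',T_i,\epsilon_i)$, $i=1,2$, be triples with the same curvatures. Suppose that mod $\mathfrak m$ they are filtered, with good leading parts, for a common area function vanishing on $u$ and $v$. If $T_1\simeq T_2$, then $T_1'\simeq T_2'$.

*Proof.* (a) Work mod $\mathfrak m$, and choose $u<m<v$. Take the sequence of chords $m\to l\to r\to m$, with $\mathbf y$ stationary. Add an identity arrow from the first $m$ to the last. This is a triangular structure, and cancelling the identity arrow gives $C\mathbf y$. With Proposition 3, this proves the first claim.

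By Lemma 2(c), $F^+$ acts on triples. Cut the circle at a mark that $F^+$ removes. Filter by the position of the point that $F^+$ erases, treating the column as one position. All arrows, and all components of $F^+\epsilon$, move this point weakly to the left.

The graded pieces are the triples $(C(\mathbf y\setminus y),\mathbf y\setminus y,\epsilon)$ and one triple $(\operatorname{Cone}(1_{\mathbf y}),0,0)$. Goodness is preserved by extensions, and $F^+$ preserves extensions and contractibility. The second claim follows by induction.

(b) By the two tests of §2, each of the four maps
$$\operatorname{Hom}(T_i',T_j')\to\operatorname{Hom}(F^-T_i',T_j)$$
is a quasi-isomorphism. Let $f:T_1\to T_2$ and $g:T_2\to T_1$ be homotopy inverses. Choose closed $f'$ and $g'$ with $\epsilon_2F^-f'\simeq f\epsilon_1$ and $\epsilon_1F^-g'\simeq g\epsilon_2$. Then $\epsilon_1F^-(g'f')\simeq\epsilon_1$, so $g'f'\simeq1$. Likewise $f'g'\simeq1$. ∎

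## 5. The construction

### A transfer lemma

Let $\Lambda(a,b)$ be the matrix factorization with arrows $a:e_0\to e_1$ and $b:e_1\to e_0$. Tensoring with it adds $ab$ to the curvature.

Fix an area function, and let $\Psi$ be one of three operations:

- the identity;
- $F^-$, where $\phi(u)+\phi(v)=0$;
- adjoining variables $u,v$ and tensoring with $\Lambda(u+u',v+v')$, where $\phi(u)+\phi(v)=0$, $\phi(u')>\phi(u)$ and $\phi(v')>\phi(v)$.

In the last case, let $\Psi_0=-\otimes\Lambda(u,v)$, and let $\kappa$ be the remaining part of the differential. It has positive area. In the other cases let $\Psi_0=\Psi$ and $\kappa=0$.

**Lemma 5.** Let $T$ be filtered, with leading part $B$. Let $B'$ be homogeneous, and let $\epsilon_0:\Psi_0B'\to B$ be closed, of degree and area zero. Suppose that $\xi\mapsto\epsilon_0\Psi\xi$ is a quasi-isomorphism
$$\operatorname{End}(B')\to\operatorname{Hom}(\Psi_0B',B).$$
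Let $\omega$ be a sum of quadratic monomials of positive area, such that $\Psi$ turns curvature $W_{B'}+\omega$ into $W_T$.

Then there are a filtered structure $T'$ of curvature $W_{B'}+\omega$ and a closed filtered morphism $\epsilon:\Psi T'\to T$, with leading parts $B'$ and $\epsilon_0$.

*Proof.* This is the usual Kuranishi iteration. The cone of the quasi-isomorphism has differential
$$\nabla(\xi,\eta)=(\partial\xi,\ \partial\eta+\epsilon_0\Psi\xi).$$
Choose a graded $\mathbb F$-linear contraction $h$ of it with $h^2=0$. Write $\delta_T=\delta_B+\beta$. We seek $\delta_{T'}=\delta_{B'}+\xi$ and $\epsilon=\epsilon_0+\eta$. The required equations say that $E=\nabla(\xi,\eta)+Q$ vanishes, where
$$Q=(\omega+\xi^2,\ \ \beta\epsilon+\epsilon\kappa+\eta\,\Psi\xi).$$

Starting from zero, iterate
$$(\xi,\eta)\longmapsto hQ(\xi,\eta).\tag{2}$$
The lowest area of the difference between successive iterates strictly increases. The iterates lie in a finite-dimensional space, so they reach a fixed point. All its terms have positive area.

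At the fixed point, $hE=h\nabla hQ+hQ=0$, so $E=h\nabla E$. Differentiating the two equations gives
$$\nabla E=\bigl(\xi E_1+E_1\xi,\ \ \beta E_2+E_2(\kappa+\Psi\xi)+\eta\,\Psi E_1\bigr).$$
If $E$ were nonzero, its lowest-area terms could not occur in $h\nabla E$. Hence $E=0$. ∎

In each application below, the cone is a direct sum of complexes that each depend only on a pair of configurations. We choose $h$ on these summands once and for all, compatibly with all their gradings. Then (2) is a fixed rule for computing $\delta_{T'}$ from $\delta_T$. It preserves every grading for which its input is homogeneous.

### Slices of the diagram

By a planar isotopy, make $D$ rectilinear, with one horizontal segment in each piece. At a crossing, the lower strand moves horizontally beneath its neighbour. This gives a grid diagram of size $N$. Number its rows $0,\dots,N-1$ from the top.

Give the $O$ and the $X$ in row $0$ the variables $U$ and $V$. Give each other marking its own variable. We speak of $U$-type and $V$-type variables.

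Widen each vertical segment to a thin column. Place its two markings at distinct horizontal positions, with the upper marking on the side facing its horizontal segment. The positions of the markings outside row $0$ serve as marks on $S^1$.

We process a row by first inserting both marks of each column that starts in that row (a *cup*), and then removing the two marks of the row (a *cap*). At every stage, the current marks are paired by arcs made of the columns and rows already processed.

Let $u_0,v_0$ be the ends of the arc through row $0$, and let $u_i,v_i$ be the ends of the other arcs. Put
$$W=UV+Vu_0+Uv_0+\sum_{i\ge1}u_iv_i .$$
Call an area function *null* if all these monomials have area zero. One example is the Alexander function, which is $-1$ on $U$-type variables and $+1$ on $V$-type variables.

A structure of curvature $W$ is *admissible* if both of the following hold, with suitable shifts:

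- it is homogeneous for every null function;
- for some area function $\phi$, all terms of $\delta$ and all monomials of $W$ have positive area.

We start below row $0$, with $Y=\{u_0,v_0\}$. There is one generator, with a point in each of the two intervals. Its differential is
$$\delta=V\tau_{u_0}+U\tau_{v_0},$$
where $\tau_p$ is the transposition across $p$. Its curvature is $Vu_0+Uv_0+UV\Omega_+\Omega_-=W$. It is admissible, with $\phi(U)=\phi(V)=1$ and $\phi(u_0)=\phi(v_0)=0$.

### Three operations

Let $T$ be admissible, with area function $\phi$.

**Pruning.** The leading part of $T$ has zero differential. The inclusion of its nondegenerate generators is therefore a homotopy equivalence. Lemma 5, with $\Psi$ the identity, gives an equivalent admissible structure on those generators. We prune after each cup and each cap.

**Cup.** Extend $\phi$ by zero on the new marks $u,v$. Let the generators of $T$ be $\mathbf y_i$, and put $B'=\bigoplus C\mathbf y_i$. By Lemma 4(a), Lemma 5 applies with $\Psi=F^-$ and $\omega=W$. It gives a filtered triple $(T',T,\epsilon)$ with good leading part.

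Now raise $\phi(u)$ and $\phi(v)$ by a small $t>0$, and lower the area of one old mark by $2t$. All terms of $\delta_{T'}$ and of $W+uv$ become positive. A null function for $W+uv$ restricts to one for $W$, so $T'$ is admissible.

**Cap.** Let $I$ be the horizontal segment, with left end $u$ and right end $v$. These may be of either type. They occur in $W$ only in two terms $uv'+u'v$.

Since $D$ is a knot diagram, $u$ and $v$ lie on different arcs unless this is the last row. So we can add a null function to $\phi$ to arrange $\phi(u)+\phi(v)=0$. In the last row this equation holds automatically. Positivity of the terms of $W$ now gives $\phi(u')>\phi(u)$ and $\phi(v')>\phi(v)$.

Split $F^+\mathbf x=B_I\oplus B_O$, according to whether the erased point lies inside or outside $I$. Its differential has the form
$$\delta_0+u\alpha+v\alpha'+uv\gamma,\qquad \alpha:B_I\to B_O,\quad\alpha':B_O\to B_I,$$
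where $\delta_0$ is triangular and preserves the splitting. The coefficients of $u$, $v$ and $uv$ in the curvature equation say that $\alpha$ and $\alpha'$ are homotopy inverses with respect to $\delta_0$. Define
$$\epsilon_0:(B_I,\delta_0)\otimes\Lambda(u,v)\to F^+\mathbf x$$
to be the inclusion $\iota$ on $e_0$, and $(\alpha+v\gamma)\iota$ on $e_1$. It is closed, because $\partial\iota=u(\alpha+v\gamma)\iota$ and $\partial^2\iota=uv\,\iota$. It is an equivalence mod $\mathfrak m$, and hence an equivalence.

The endomorphism complex of $\Lambda(u,v)$ over $\mathbb F[u,v]$ has homology $\mathbb F\cdot1$. So Lemma 5 applies to $F^+T$ with the third choice of $\Psi$. It gives a structure $T'$ on the sum of the $B_I$, not involving $u$ or $v$, such that
$$F^+T\simeq T'\otimes\Lambda(u+u',v+v').\tag{3}$$
The curvature of $T'$ is $W$ with $uv'+u'v$ replaced by $u'v'$, as required.

The leading part of $T'$ is triangular, so a small change of shifts makes all its terms positive. A new null function extends to an old one by $\phi(u)=\phi(u')$ and $\phi(v)=\phi(v')$. Hence $T'$ is admissible.

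At the last row we keep only the degree and the Alexander grading. The slice is then empty and the curvature is $UV+UV=0$. The result is a bigraded complex over $\mathbb F[U,V]$, which we call $\mathcal K(D)$.

### The generators

After pruning, a generator occupies a subset of the intervals of $S^1\setminus Y$.

A cup in an occupied interval leaves the intervals on both sides of the column occupied. A cup in an unoccupied interval occupies exactly one of them, in either way. A cap erases one point in $I$ and discards degenerate results.

Combining these operations gives the following rules. We call the sequences of choices allowed by the rules *partial Kauffman states*.

- **Maximum.** The new inner interval is unoccupied. If the interval being split was occupied, both of its parts are occupied. Otherwise exactly one is.
- **Minimum.** The inner interval must be occupied. At most one of the two merging intervals is occupied, and their union is occupied exactly when one of them is.
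- **Crossing.** If the top quadrant is unoccupied, place a marker there and leave the bottom quadrant unoccupied. Otherwise place a marker in the bottom quadrant or in an unoccupied side quadrant. That quadrant becomes occupied.

To see that complete sequences are Kauffman states, consider a region of $S^2\setminus D$. It is a disc, and the slices cut it into pieces whose adjacency graph is a tree. Orient an edge of the tree upwards if its interval is occupied, and downwards otherwise. Put a star at the top of each of the two regions adjacent to the marked edge.

The rules say that each vertex either has exactly one outgoing edge, or is a sink carrying one marker or star. A tree has one more vertex than it has edges. So each region contains exactly one marker or star, and all its edges point towards it. Conversely, any such placement of markers determines the orientations.

Thus the generators of $\mathcal K(D)$ are exactly the Kauffman states. This proves part (1) of the theorem and the statement about generators in part (2).

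## 6. Comparison with the grid complex

Take any set of columns that includes the two columns meeting row $0$. Use all their markings outside row $0$ as marks. Let $\mathbf g$ have one point in each gap between columns.

Define a structure $G$ with the single generator $\mathbf g$ by
$$\delta_G=\sum_{x<x'<x+1}c(x,x')\,\tau(x,x').$$
Here $c(x,x')$ is the product of those of $U,V$ whose columns lie between $x$ and $x'$. For two columns, $G$ is our initial structure.

**Lemma 6.** The curvature of $G$ is $UV$ plus the sum, over its columns, of the product of the two variables in the column. Suppose all $N$ columns are used, and let $F_i^+$ remove the marks of row $i$. Then $F_{N-1}^+\cdots F_1^+G$ is the grid complex, with a separate variable for each marking.

*Proof.* The differentials of the adjacent transpositions give the column terms. Transpositions with no common endpoint commute, so their products cancel in pairs. Those with a common left endpoint, or a common right endpoint, have product zero.

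There remain the two products of $\tau(x,y)$ and $\tau(y,x')$.

- If $x'<x+1$, they cancel the two resolutions of $\tau(x,x')$ at $y$.
- If $x'>x+1$, they have double crossings.
- The products with $x'=x+1$ sum to $UV\sum_{x\ne y}t_xt_y^{-1}=UV\Omega_+\Omega_-=UV$.

This proves the curvature formula.

Number the horizontal circles so that row $i$ lies below circle $i$, and row $0$ lies between circles $N$ and $1$. A generator of $F_{N-1}^+\cdots F_1^+G$ is an ordering of $\mathbf g$. Placing the $i$-th erased point on circle $i$, and the last point on circle $N$, identifies it with a grid state.

An arrow introduced by $F_i^+$ is a rightward chord. It survives the later functors exactly when its strand is erased, say at stage $j$, before any point that it passes. Its coefficient is the product of the marks of rows $i,\dots,j-1$ along the chord. These arrows are the empty rectangles that avoid row $0$.

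A term $\tau(x,x')$ survives exactly when its rightward strand is erased first, at stage $i$, then all the points between $x$ and $x'$, and then its leftward strand, at stage $j>i$. It collects the markings between $x$ and $x'$ in rows $0,\dots,i-1$ and $j,\dots,N-1$. These arrows are the empty rectangles that cross row $0$. ∎

Let $G'$ be obtained from $G$ by adding a column $[l,r]$ with marks $u,v$. Fix an area function that vanishes on $u$ and $v$ and makes all terms of $\delta_G$ positive.

**Lemma 7.** There is a filtered triple $(G',G,\epsilon_G)$ whose leading part is homotopy equivalent, as a triple, to $(C\mathbf g,\mathbf g,\epsilon)$.

*Proof.* Write the generator of $G'$ as $\mathbf g_0\cup\{l,r\}$. Identify $\mathbf g$ with $\hat l=\mathbf g_0\cup r$. For $x<x'<x+1$, the differential $\delta$ of $F^-G'$ has the following arrows:

1. $[x'\to x]:\hat x\to\hat x'$;
2. $c(x,x')[x\to x']:\hat x'\to\hat x$;
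3. $c(x,x')\tau(x,x'):\hat y\to\hat y$, if no lift of $y$ lies in $[x,x']$.

Arrows of types 1 and 3 have an extra factor $uv$ when they span the new column.

**Cancelling the degenerate generators.** For $y\in\mathbf g_0$, the generator $\hat y$ is contracted by $\tau(l,r)$. Let $\sigma$ be this map on those generators, and zero on $\hat l\oplus\hat r$. Let $\pi$ be the projection to $\hat l\oplus\hat r$. Put
$$\Sigma=\sum_{j\ge0}(\delta\sigma)^j .$$

In a nonzero product, an arrow between two factors $\sigma$ must move $l$ or $r$, so it has type 3. It cannot span $[l,r]$, since that would produce a double crossing. It therefore has positive area, and the sum is finite.

From $d\sigma=1+\pi$, $\sigma^2=0$ and the curvature equation we obtain
$$d(\pi\Sigma)=(\pi\Sigma)\delta+\delta'(\pi\Sigma),\qquad\text{where }\ \delta'=\pi\Sigma\delta\pi .$$
We claim that the component $\hat l\to\hat l$ of $\delta'$ is $\delta_G$, and that the component $\hat r\to\hat l$ is zero. It then follows that the $\hat l$-component $\epsilon_G$ of $\pi\Sigma$ is a closed morphism to $G$.

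**The nonzero paths.** Consider a nonzero product $\delta\sigma\cdots\sigma\delta$ from $\hat l$ or $\hat r$ to $\hat l$. All its intermediate generators equal a single $\hat y$. Choose lifts with $y<l<r<y+1$.

Because double crossings vanish, the first arrow is $[y\to l]$ if the path starts at $\hat l$, and $[y+1\to r]$ if it starts at $\hat r$. The last arrow is $[l\to y]$. Each interior arrow is $\tau(x,l)$ with $y<x<l$, or $\tau(r,x)$ with $r<x<y+1$.

Call these arrows left and right *steps*, and call the length of a step's interval its *reach*. The first and last steps have greater reach than any interior step on the same side.

Suppose two consecutive steps are on the same side and are not the first and last. There are two cases.

- The second has reach at most that of the first. Then the strands they bring to the column crossed during the first step, and they cross again in the following $\sigma$.
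- The second has greater reach. Then the strands they send out cross during the second step, and they already crossed in the $\sigma$ preceding the first.

Both cases give zero. So in a path with an interior step, the steps $s_0,s_1,\dots$ alternate sides. The strand $P_i$ brought in by $s_i$ is then sent out by $s_{i+1}$.

Suppose $s_{i+2}$ is interior, with reach at most that of $s_i$. Then $P_i$ and $P_{i+2}$ crossed during $s_i$. To avoid a second crossing, $s_{i+3}$ must have smaller reach than $s_{i+1}$. In particular $s_{i+3}$ is interior.

If $s_2$ were interior, induction would show that the path never ends. So only three kinds of path remain:

- $[y\to l],\ \sigma,\ [l\to y]$, which gives $c(y,r)\tau(y,r)$;
- $[y\to l],\ \sigma,\ \tau(r,x),\ \sigma,\ [l\to y]$, which gives $c(y,x)\tau(y,x)$;
- $[y+1\to r],\ \sigma,\ [l\to y]$, which gives $t_y^{-1}[l\to r]$.

The first two kinds, together with the arrows of type 3 at $\hat l$, give every term of $\delta_G$ exactly once. The third kind, together with the two direct arrows $\hat r\to\hat l$, gives $(1+\Omega_-)[l\to r]=0$. This proves the claim.

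**The leading part.** The leading differential of $G'$ is $\tau(l,r)$, and that of $G$ is zero. The leading part of $\epsilon_G$ is the identity on $\hat l$, and $[l\to y]\sigma$ on $\hat y$.

Take $\mathbf y=\mathbf g_0\cup g\cong\mathbf g$, with $g$ just to the left of $l$. In $C\mathbf y$, cancel the degenerate generator $\mathbf y\cup l$. This leaves $\mathbf y\cup r$ with differential $\tau(g,r)$, which is the leading part of $G'$. The resulting equivalence into $C\mathbf y$ is
$$\iota=1+\tau(g,l)[r\to l].$$
The second term contributes nothing to $\epsilon F^-\iota$, because its strand ending at $l$ overtakes another strand. The first term gives the leading part of $\epsilon_G$. ∎

**Proposition 8.** At any stage of the construction, let $T$ be the current structure, and let $G$ use the columns inserted so far. Let $F$ be the composite of the functors $F^+$ for the caps so far. Let $\mathbf\Lambda$ be the tensor product of their factors in (3). Then
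$$FG\simeq T\otimes\mathbf\Lambda,$$
compatibly with the degree and the Alexander grading.

*Proof.* This holds at the start. It is preserved by pruning, and it is preserved by a cap because of (3).

Consider a cup, performed using the area function $\phi$ of $T$. We extend $\phi$ to the marks already removed, so that each processed row other than row $0$ has total area zero, and each old column not meeting row $0$ has positive total area.

On an arc that avoids row $0$, this is possible because the areas of its columns need only add up to $\phi(u_i)+\phi(v_i)$, which is positive. On the arc through row $0$, choose the values successively, working inwards from its two ends. Finally take $\phi(U)$ and $\phi(V)$ large, which changes nothing mod $\mathfrak m$.

Now all terms of $\delta_G$ are positive, and $F$ respects area. By Lemmas 7, 2(c) and 4(a), the triple $(FG',FG,F\epsilon_G)$ is filtered with good leading part.

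Mod $\mathfrak m$, the same is true of $(T'\otimes\mathbf\Lambda,\,T\otimes\mathbf\Lambda,\,\epsilon\otimes1)$, since the differential of $\mathbf\Lambda$ vanishes there. Lemma 4(b) gives $FG'\simeq T'\otimes\mathbf\Lambda$. All the maps used respect the two gradings, and the lifts in Lemma 4(b) can be chosen to do so. ∎

**Proof of part (2).** By Lemma 6 and Proposition 8, the grid complex with separate variables is homotopy equivalent to $\mathcal K(D)\otimes\mathbf\Lambda$.

Set every $V$-type variable equal to $V$. Then $\mathbf\Lambda$ becomes the Koszul complex on the elements $u+u'$, one for each of the rows $1,\dots,N-1$. Here $u$ is the $U$-type variable of the row, and $u'$ is either $U$ or a variable of a later row.

These elements are polynomial coordinates over $\mathbb F[U,V]$. So their Koszul complex is homotopy equivalent to $\mathbb F[U,V]$. Hence $\mathcal K(D)$ is homotopy equivalent over $\mathbb F[U,V]$ to the complex in the grid theorem, and therefore to $CFK(K)$.

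Our relative gradings agree with the usual ones, because any two grid states are connected by a sequence of empty rectangles. The identification with $\mathcal J(K)$ follows from [OS2, Theorem 1.1]. ∎

## 7. Running time

There are $O(N)$ operations. Each involves at most $w+4$ marks and $O(ws)$ generators. By (1), each changes the degree shifts by $O(w)$. So every matrix entry that occurs has degree $O(wN)$.

By Lemma 1(b), the graded pieces of the cone needed in Lemma 5 have dimension at most $s^2N^{O(w)}$. Products and differentials of diagrams are explicit, and the proof of Lemma 1 expresses them in the basis. The contraction $h$ is found in the required degrees by linear algebra.

The number of iterations of (2) is at most the number of distinct areas, which is at most the same dimension. The positive area functions are used only to prove termination, so they need not be computed. The total time is $(sN^w)^{O(1)}$. This proves part (3) and completes the proof of the theorem. ∎
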